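\documentclass[10pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{rem}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\al}{\alpha}
\newcommand{\pa}{\partial}
\newcommand{\ep}{\varepsilon}
\newcommand{\vt}{\vartheta}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\re}{Re}
\numberwithin{equation}{section}

\begin{document}

\title{Density of smooth stationary and rotating solutions for the generalized surface quasi-geostrophic equations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that every integrable function on the plane is a strong $L^1$ limit of smooth, compactly supported stationary solutions of the SQG equation. In particular, the initial data of global smooth solutions are dense in $L^1$. The same holds for solutions rotating with any prescribed angular velocity, within the class of nonnegative functions, and for the generalized equation with $1\le\al<2$. SQG is exactly the threshold: rotating solutions are nowhere dense in $L^1$ if $\al<1$, and nowhere dense in $L^p$ if $\al=1$ and $1<p<\infty$.
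\end{abstract}

\section{Introduction}

We study the generalized surface quasi-geostrophic (gSQG) equation in $\R^2$,
\begin{equation}\label{gsqg}
\pa_t\theta+u\cdot\nabla\theta=0,\qquad u=-\nabla^\perp(-\Delta)^{-1+\frac\al2}\theta,\qquad 0<\al<2 .
\end{equation}
For $\al=1$ this is the SQG equation \cite{CMT}, and $\al=0$ would give the 2D Euler equation. The question we address is how large the set of initial data with a global smooth solution is. We show that for $\al\ge1$ it is dense in $L^1$, and that the stationary solutions alone are already dense.

Radial functions are stationary, but other global solutions have been hard to find. Rotating patches near the disk were constructed by Hassainia and Hmidi \cite{HH} for $\al<1$. Castro, C\'ordoba and G\'omez-Serrano obtained them for $1\le\al<2$ in \cite{CCG}, the starting point of the present work, and later found smooth rotating solutions of SQG close to a radial profile \cite{CCG2}. Gravejat and Smets \cite{GS} constructed smooth travelling pairs. Solutions concentrated near relative equilibria of point vortices appear in \cite{ADPMW,GGS,HW}, quasiperiodic patches in \cite{GIP}, and a global smooth solution that is not a rigid motion in \cite{CFMS}. In the other direction, Silvestre has recently shown that smooth SQG solutions on $\T^2$ can blow up, as reported in the introduction of \cite{Sad}.

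Less is known about stationary solutions. G\'omez-Serrano, Park, Shi and Yao \cite{GPSY} proved that a smooth, nonnegative, compactly supported stationary Euler vorticity is radial. They reached the same conclusion for gSQG when the superlevel sets are simply connected. Smooth nonradial stationary solutions of SQG with finite energy were obtained only this year, by Castro, Fern\'andez and Garc\'ia \cite{CFG}. These change sign, and consist of a radial profile and a regular polygon of many small bubbles.

Approximation theorems of $h$-principle type are known for rough weak solutions built by convex integration. See Choffrut and Sz\'ekelyhidi \cite{CS} for stationary Euler flows and Isett and Ma \cite{IM} for SQG; stationary weak solutions of SQG are constructed in \cite{CKL}. The solutions in this paper are classical, and it is the scalar $\theta$ itself that converges, in norm.

\subsection{The equation for the rotating solutions}

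Write $K_0(x)=|x|^{-\al}$, and denote convolution with a kernel by juxtaposition. Then $(-\Delta)^{-1+\al/2}\theta=C(\al)K_0\theta$ with $C(\al)>0$. We identify $\R^2$ with $\mathbb C$, so that $x^\perp=ix$. The function $\theta(e^{-i\Omega t}x)$ solves \eqref{gsqg} if and only if
\begin{equation}\label{rot}
\nabla^\perp\Big(C(\al)K_0\theta+\frac\Omega2|x|^2\Big)\cdot\nabla\theta=0 .
\end{equation}
Let $\mathcal V_\Omega$ be the set of solutions $\theta\in C_c^\infty(\R^2)$ of \eqref{rot}. The stationary solutions form $\mathcal V_0$.

It is convenient to keep translation invariance. For $\omega\in\R$ put $K(x)=K_0(x)+\frac\omega2|x|^2$ and consider
\begin{equation}\label{steady}
\nabla^\perp(K\theta)\cdot\nabla\theta=0 .
\end{equation}
If $\theta\in C_c^\infty$ solves \eqref{steady} and $\int\theta\ne0$, then its translate with center of mass at the origin belongs to $\mathcal V_\Omega$, with $\Omega=C(\al)\omega\int\theta$.

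\subsection{Functional spaces}

In this subsection $1\le\al<2$. The following spaces describe deformations of a regular $N$-gon, where $N$ is large and odd. Let $s_m=2\pi m/N$ and
\begin{gather*}
L=\frac1N\sum_{m=1}^{N-1}\Big(2\sin\frac{s_m}2\Big)^{-\al},\qquad
[\phi]=\frac1{NL}\sum_{m=1}^{N-1}\Big(2\sin\frac{s_m}2\Big)^{-\al}\phi(s_m),\\
U_k(t)=\frac{\sin(kt/2)}{\sin(t/2)},\qquad \lambda_k=\frac{[U_k^2]}{k^2},\qquad \ell(\rho)=\int_\rho^5t^{-\al}\,dt\quad(0<\rho\le4).
\end{gather*}
As $\rho\to0$ we have $\ell(\rho)\to\infty$ because $\al\ge1$, and $\int_0^\rho\ell\lesssim\rho\ell(\rho)\to0$ because $\al<2$.

Let $I_N=\{k\in\mathbb Z\setminus\{0\}:|k-1|\le\frac{N-1}2\}$. Let $X_N$ be the real vector space of functions $\zeta(s)=\sum_{k\in I_N}\hat\zeta_ke^{iks}$ with $\hat\zeta_1\in\R$. For $\zeta\in X_N$, and for a linear functional $F\xi=\re\sum\overline{F_k}\hat\xi_k$ on $X_N$ with $F_1\in\R$, set
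\[
\|\zeta\|_W=\sum|k||\hat\zeta_k|,\qquad \|\zeta\|_*^2=\sum k^2\lambda_k|\hat\zeta_k|^2,\qquad \|F\|_Y=\sum\frac{|F_k|}{|k|\lambda_k}.
\]
We also write $\|\cdot\|_*$ for the induced norms of linear and bilinear forms.

\begin{prop}\label{weights}
We have $L\asymp\ell(1/N)\to\infty$, and $[\phi]\to\phi(0)$ for every continuous $2\pi$-periodic $\phi$. Uniformly in $N$ and $k\in I_N$,
\[
[\,|U_k|\,]\lesssim|k|\lambda_k,\qquad \lambda_k\gtrsim\frac1{\log(2|k|)},\qquad\lambda_k\gtrsim\frac1L .
\]
\end{prop}

\begin{proof}
Let $S(t)=\sum_{1\le m\le t}m^{-\al}$. Then $L\asymp N^{\al-1}S(N)\asymp\ell(1/N)$. The points $s_m$ outside a fixed neighborhood of $2\pi\mathbb Z$ have total weight $O(1/L)$, so $[\phi]\to\phi(0)$.

For $m\le N/2$, the points $s_m$ and $s_{N-m}$ have weight $\asymp m^{-\al}/S(N)$, and $|U_k(s_m)|\le\min(|k|,N/2m)$. Moreover $|U_k(s_m)|\gtrsim|k|$ if $m\le\max(1,N/2|k|)$. Hence
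\[
\frac{[\,|U_k|\,]}{|k|}\lesssim\frac{S(N/|k|)}{S(N)}\lesssim\lambda_k .
\]
To conclude, use $S(N/|k|)\ge1$, $S(N)-S(N/|k|)\lesssim\log(2|k|)$ and $S(N)\lesssim L$.
\end{proof}

\subsection{Theorems and outline of the proofs}

The main result is proved in Section \ref{secdense}.

\begin{theorem}\label{main}
Let $1\le\al<2$ and $\Omega\in\R$. For every $\theta_0\in L^1(\R^2)$ and $\ep>0$ there is $\theta\in\mathcal V_\Omega$ with $\|\theta-\theta_0\|_{L^1}<\ep$. If $\theta_0\ge0$, one can take $\theta\ge0$.
\end{theorem}

The consequence for the evolution is immediate.

\begin{corollary}
Let $1\le\al<2$. The data in $C_c^\infty(\R^2)$ whose solution of \eqref{gsqg} is smooth for all time, with all Sobolev norms constant, are dense in $L^1$. For every $\theta_0\in L^1$ and every $\Omega$, the function $\theta_0(e^{-i\Omega t}x)$ is a limit of such solutions in $L^\infty(\R;L^1)$.
\end{corollary}

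Thus any blow-up can be removed by an $L^1$-small change of the datum. Also, a strong limit of smooth solutions need not be a solution, even when the limit is smooth. Section \ref{secrigid} contains the converse.

\begin{theorem}\label{rigid}
Let $0<\al<2$ and $1\le p<\infty$ satisfy $(1-\al)p<2<(3-\al)p$. Then $\bigcup_\Omega\mathcal V_\Omega$ is nowhere dense in $L^p(\R^2)$.
\end{theorem}

Together, the two theorems show that $\mathcal V_\Omega$ is dense in $L^1$ if and only if $\al\ge1$. For SQG and $1\le p<\infty$, it is dense in $L^p$ if and only if $p=1$.

\begin{rem}
We do not decide the range $\al>1$, $1<p\le2/(3-\al)$. The approximating solutions are very large on a very small set, and Theorem \ref{rigid} shows that in general this cannot be avoided.
\end{rem}

Here is the idea behind Theorem \ref{main}. We approximate $\theta_0$ by a function which is constant on each disk of a packing, and surround each disk with a necklace of $N$ vortices of tiny total mass. The energy of a necklace is of order $L$, which diverges with $N$ exactly when $\al\ge1$. The necklace then behaves like a membrane under very large tension. A thin layer of bounded amplitude along it supplies the pressure that balances the tension, and the disk becomes a rigid body. Neighboring necklaces repel each other with a force that is infinite at contact. If the packing is jammed, these contact forces balance whatever forces $\theta_0$ exerts on itself.

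Several ingredients have precedents. Polygons with many vertices are used in \cite{CFG}, following del Pino, Musso, Pacard and Pistoia \cite{DMPP}. The local character of the Riesz energy on curves for exponents $\al\ge1$ is known in potential theory \cite{MMRS}. Infinitesimal jamming is taken from the rigidity theory of packings \cite{Con}. Our last step is a Lyapunov--Schmidt desingularization in the spirit of \cite{ADPMW}; we prove the version we need, which gives $C^\infty$ cores and allows degenerate equilibria. Theorem \ref{rigid} is related to the concentration-cancellation of DiPerna and Majda \cite{DM}.

\section{Density for $1\le\al<2$}\label{secdense}

Write $B_r$ for the disk of radius $r$ centered at the origin. We will prove the following statement.

\begin{prop}\label{core}
Let $\omega\in\R$, $\theta_0\in C_c(B_1)$ and $\ep>0$. There is a solution $\theta\in C_c^\infty(B_2)$ of \eqref{steady} with $\|\theta-\theta_0\|_{L^1}<\ep$, and $\theta\ge0$ if $\theta_0\ge0$.
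\end{prop}

\begin{proof}[Proof of Theorem \ref{main}]
The functions $\theta_0\in C_c$ with $\int\theta_0\ne0$ and $\int x\theta_0=0$ are dense in $L^1$, because a nonnegative bump of small mass placed far away corrects the first moment. The same holds among nonnegative functions. So we take such a $\theta_0$. The dilation $\theta\mapsto\theta(R\,\cdot)$ maps $\mathcal V_\Omega$ onto $\mathcal V_{R^\al\Omega}$, so we may assume $\theta_0\in C_c(B_1)$.

Let $\omega=\Omega/(C(\al)\int\theta_0)$, and let $\theta_n\to\theta_0$ be given by Proposition \ref{core}. The centers of mass $x_n$ of $\theta_n$ tend to $0$. The functions $(\int\theta_0/\int\theta_n)\,\theta_n(\cdot+x_n)$ belong to $\mathcal V_\Omega$ and converge to $\theta_0$.
\end{proof}

We prove Proposition \ref{core} in six steps.
\begin{enumerate}
\item Almost all of $B_1$ can be filled by a jammed packing of small disks.
\item Rigid disks carrying a small mass on their boundaries have an energy minimum near this packing.
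\item Necklaces of point vortices, with their layers, are described by a finite dimensional energy $E$.
\item The leading part of $E$ is nondegenerate, uniformly in $N$.
\item The remainder is of lower order, and $E$ reduces to the energy of Step 2.
\item The point vortices can be replaced by smooth cores.
\end{enumerate}

\subsection{Step 1}

\begin{lemma}\label{packing}
There are finite families of disks $B(c_j^*,r_j)\subset B_1$, $1\le j\le J$, pairwise disjoint and with $c_j^*\neq0$, whose radii and uncovered area are as small as we wish, and which have the following property. Suppose that $v_1,\dots,v_J\in\R^2$ satisfy
\begin{equation}\label{jam}
\begin{aligned}
(c_i^*-c_j^*)\cdot(v_i-v_j)&\ge0&&\text{if the disks $i$ and $j$ are tangent},\\
c_j^*\cdot v_j&\le0&&\text{if the disk $j$ is tangent to }\pa B_1 .
\end{aligned}
\end{equation}
Then there is $t\in\R$ such that $v_j=t(c_j^*)^\perp$ for all $j$.
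\end{lemma}

\begin{proof}
Let $m$ be large and $\varsigma=\sin(\pi/m)$. Let $q=1-\sqrt3\,\varsigma+O(\varsigma^2)$ solve $|1-qe^{i\pi/m}|=(1+q)\varsigma$. Level $l=0,\dots,l_0$ consists of the $m$ disks with centers and radii
\[
\frac{q^l}{1+\varsigma}\,e^{i\pi(2n+l)/m}\quad(0\le n<m),\qquad \frac{q^l\varsigma}{1+\varsigma}.
\]
Each disk is tangent to two disks of its own level and to two of each adjacent level. Level $0$ is tangent to $\pa B_1$. Levels that are not adjacent are disjoint, since $q^2(1+\varsigma)<1-\varsigma$.

The gaps between consecutive levels are curvilinear triangles. We inscribe a disk in each, and repeat this finitely many times in the new triangular gaps. The Apollonian packing of such a gap exhausts its area \cite{KS}. So if $m$, then $l_0$, and then the number of repetitions are large, the radii and the uncovered area are small.

Let $v$ satisfy \eqref{jam}. Denote by $v_n^r$ and $v_n^\tau$ the radial and angular components of the velocities in one level. Tangency within the level gives
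\[
\sin(\pi/m)(v_n^r+v_{n+1}^r)+\cos(\pi/m)(v_{n+1}^\tau-v_n^\tau)\ge0 .
\]
If $v_n^r\le0$ for all $n$, summing shows that $v_n^r=0$, and then that $v_n^\tau$ is constant. This applies to level $0$. After subtracting a rotation, level $0$ is at rest.

Suppose that level $l$ is at rest. A disk of level $l+1$ satisfies $v\cdot n_\pm\le0$, where $n_\pm$ point towards its two neighbors in level $l$. These vectors are symmetric about the radial direction and have positive radial component, because $q<\cos(\pi/m)$. Hence $v^r\le0$ throughout the level. It follows that $v^r=0$, and then $v\cdot n_\pm\le0$ gives $v^\tau=0$. Finally, the center of an inscribed disk lies inside the triangle formed by the centers of its three earlier neighbors. It is therefore at rest if they are.
\end{proof}

\subsection{Step 2}

Put $a_j=\theta_0(c_j^*)$. We fix a packing so fine that $\sum a_j1_{B(c_j^*,r_j)}$ is within $\ep/4$ of $\theta_0$ in $L^1$, and we set
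\[
\sigma=\frac{\ep}{4(J+1)} .
\]
We enlarge the container slightly and give it the index $0$: thus $c_0=0$, $r_0=1+\kappa$ and $a_0=0$. For centers $c=(c_1,\dots,c_J)$ the gaps are
\[
g_{0j}(c)=r_0-r_j-|c_j|,\qquad g_{ij}(c)=|c_i-c_j|-r_i-r_j\quad(1\le i<j).
\]
Let $\nu_j$ be the uniform probability measure on $\pa B(c_j,r_j)$. When all gaps are positive, define
\[
m_j=a_j1_{B(c_j,r_j)}+\sigma\nu_j,\qquad \mathcal E(c)=\sum_{0\le i<j\le J}\la m_i,Km_j\ra,\qquad \bar a=\sum_ja_j1_{B(c_j,r_j)} .
\]
Let $\mathcal M$ be the orbit of $c^*$ under rotations about the origin.

\begin{lemma}\label{minimum}
There is $C>0$ with the following property. For every small $\kappa>0$ there is a nonempty bounded open set $\mathcal G\subset(\R^2)^J$ such that all gaps are positive on $\overline{\mathcal G}$, $\dist(\cdot,\mathcal M)\le C\kappa$ on $\overline{\mathcal G}$, and
\[
\min_{\overline{\mathcal G}}\mathcal E<\min_{\pa\mathcal G}\mathcal E .
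\]
\end{lemma}

\begin{proof}
\emph{Confinement.} There are $\ep_1,C>0$, independent of $\kappa$, such that $\dist(\cdot,\mathcal M)\le C\kappa$ on the compact set
\[
\mathcal Q=\{c:\ \text{all }g_{ij}(c)\ge0,\ \dist(c,\mathcal M)\le\ep_1\}.
\]
Otherwise there are $\kappa_n$ and configurations $c^n$ with nonnegative gaps such that $t_n=\dist(c^n,\mathcal M)\to0$ and $\kappa_n/t_n\to0$. Rotate $c^n$ so that its nearest point in $\mathcal M$ is $c^*$. A limit point of $(c^n-c^*)/t_n$ is then a unit vector, orthogonal to $\mathcal M$, which satisfies \eqref{jam}. This contradicts Lemma \ref{packing}.

\emph{The force at contact.} The quadratic part of $K$ contributes a smooth function to $\mathcal E$. The rest is a sum of terms $\la m_i,K_0m_j\ra=e_{ij}(g_{ij})$, where $e_{ij}(g)$ is smooth for $g>0$. We claim that
\begin{equation}\label{contact}
e_{ij}'(g)\to-\infty\qquad\text{as }g\downarrow0 .
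\end{equation}
At distance $r$ from $c_i$, the radial derivative of $K_0\nu_i$ is
\[
-\frac\al{2\pi}\int_{-\pi}^\pi\frac{(r-r_i)+2r_i\sin^2(s/2)}{\big((r-r_i)^2+4rr_i\sin^2(s/2)\big)^{1+\al/2}}\,ds
=-(C_i+o(1))\frac{\operatorname{sign}(r-r_i)}{|r-r_i|^{\al}}
\]
as $r\to r_i$, with $C_i>0$. Outside the disk, the gradient of $K_01_{B(c_i,r_i)}$ is $O(\ell(r-r_i))$, which is of lower order. Near the place of contact, a point of the disk $j$ with tangential coordinate $s$ and depth $t$ has distance $\asymp g+s^2+t$ from the circle $i$. Hence the contribution of $\sigma\nu_j$ to $-e_{ij}'(g)$ is positive and comparable to $\int(g+s^2)^{-\al}ds\asymp g^{1/2-\al}$. The contribution of the solid disk $j$ is $O(\int_0^1(g+t)^{1/2-\al}dt)=o(g^{1/2-\al})$. This proves \eqref{contact}. In particular $\mathcal E$ extends continuously to $\mathcal Q$ with values in $(-\infty,+\infty]$, and it attains its minimum there.

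\emph{Minimizers have no contacts.} The configuration $c^\circ=(1+\kappa/2)c^*$ lies in $\mathcal Q$ and all its gaps are $\gtrsim\kappa$, so the minimum is finite. Suppose that a minimizer $c$ has a vanishing gap. Rotate it so that $|c-c^*|\le C\kappa$, and let $c(t)=c+t(c^\circ-c)$. For $0\le t\le1$,
\[
\frac d{dt}g_{ij}(c(t))=g_{ij}(c^\circ)-g_{ij}(c)+O(\kappa^2).
\]
If $\kappa$ is small, every vanishing gap opens at a rate $\gtrsim\kappa$. For small $t>0$ we get $c(t)\in\mathcal Q$, and $\mathcal E(c(t))<\mathcal E(c)$ by \eqref{contact}. This is a contradiction.

If $C\kappa<\ep_1$, the minimizers thus form a compact subset of the interior of $\mathcal Q$, on which all gaps are positive. Take for $\mathcal G$ a small neighborhood of this set.
\end{proof}

We fix $\kappa$ so small that
\begin{equation}\label{close}
\text{for every $c\in\overline{\mathcal G}$, the function $\bar a$ is within $\ep/2$ in $L^1$ of a rotation of $\theta_0$.}
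\end{equation}
From now on, constants may depend on everything chosen so far, but not on $N$.

\subsection{Step 3}

Take $(c,\varphi)\in\overline{\mathcal G}\times\T^{J+1}$ and $\zeta=(\zeta_0,\dots,\zeta_J)\in X_N^{J+1}$ with $\|\zeta\|_W\le\ep_0$. The norm of a tuple is the sum of the norms of its entries. All estimates below are uniform in these parameters. Define
\[
Z_j(s)=c_j+r_je^{i\varphi_j}\big(e^{is}+\zeta_j(s)\big),\qquad z_{jn}=Z_j(s_n),\qquad \gamma=\frac\sigma N,\qquad\mu=\gamma\sum_{j=0}^J\sum_{n=0}^{N-1}\delta_{z_{jn}} .
\]
We often write a single index $a$ for $(j,n)$. If $c_0$ is also allowed to move, the discrete Fourier transform shows that $(c_0,c,\varphi,\zeta)$ are local coordinates for $z=(z_a)$.

We choose $\ep_0$ and $\rho_0$ so small that the maps
\begin{equation}\label{polar}
(\tau,s)\mapsto c_j+\tau(Z_j(s)-c_j),\qquad|\tau-1|\le2\rho_0,
\end{equation}
are uniformly bi-Lipschitz, with disjoint images contained in $B_{3/2}$. The curves $Z_j$ divide $B_2$ into regions. For $j\geq1$, $D_j$ is the interior of $Z_j$. The region $D_0$ lies inside $Z_0$ and outside the other curves, and $D_{-1}$ lies outside $Z_0$. Put $a_{-1}=0$.

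Let $V=K_0\mu$, and let $d(x)$ be the distance from $x\in B_2$ to the union of the curves. Then $V\gtrsim1$, and there is $t_0>0$ such that
\begin{equation}\label{V}
V\ge4t_0L\quad\text{where }d\le1/N,\qquad V\lesssim\ell(d)\quad\text{where }d\ge1/N .
\end{equation}
Both bounds follow by summing over $n$, since $|x-z_{jn}|\asymp|x-Z_j(s)|+|s-s_n|$ when $Z_j(s)$ is the point of $Z_j$ nearest to $x$.

Next we choose the pressures. Let
\[
\beta_j=\frac{\sigma^2}{2r_j^\al},\qquad P_j=\frac{\al\beta_j}{2\pi r_j^2},\qquad p_{-1}=0,\quad p_0=P_0,\quad p_j=P_0+P_j\ \ (j\ge1).
\]
Fix a large constant $A>\max|a_j|$ and put $\bar p=\frac32At_0$. Choose smooth nondecreasing functions $f_j$, for $-1\le j\le J$, with
\[
f_j=a_j\ \text{ on }(-\infty,t_0],\qquad f_j=A\ \text{ on }[2t_0,\infty),\qquad\int_0^\infty(A-f_j)=\bar p+p_j .
\]
This is possible for large $A$, since the integral can take any value strictly between $(A-a_j)t_0$ and $2(A-a_j)t_0$. For $x\in D_j$ set
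\[
f(x,t)=f_j(t),\qquad\tilde F(x,t)=\int_0^tf_j,\qquad F(x,t)=p_j+\tilde F(x,t).
\]
The purpose of this choice is that $F(x,t)=At-\bar p$ for $t\ge2t_0$, in every region.

The operator $K$ is bounded on $L^\infty(B_2)$. So for large $N$ the contraction principle gives a unique $\vt\in L^\infty(B_2)$ such that
\begin{equation}\label{layer}
\vt=f(x,\psi/L),\qquad\psi=K(\mu+\vt).
\end{equation}
It satisfies $|\vt|\le A$ and $\psi=V+O(1)$, and $\vt\ge0$ if $\theta_0\ge0$. Define $d_N\to0$ by $\ell(d_N)=\sqrt L$. By \eqref{V},
\begin{equation}\label{thin}
\begin{aligned}
\psi&\ge3t_0L\ \text{ and }\ \vt=A&&\text{where }d\le1/N,\\
\psi&\le t_0L/2\ \text{ and }\ \vt=a_j&&\text{in }D_j\cap\{d\ge d_N\}.
\end{aligned}
\end{equation}
The energy of the configuration is
\begin{equation}\label{energy}
E(z)=\frac{\gamma^2}2\sum_{a\ne b}K(z_a-z_b)-\frac12\la\vt,K\vt\ra+L\int_{B_2}F(x,\psi/L)\,dx .
\end{equation}
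By \eqref{thin}, the regions $D_j$ can be kept fixed in \eqref{layer} and \eqref{energy} when $z$ changes slightly. Near the vortices $LF=A\psi-\bar pL$, and the integral of this over a fixed neighborhood is smooth in $z$. Hence $\vt$ and $E$ depend smoothly on $z$. Since $\vt$ and $F(x,\psi/L)$ vanish near $\pa B_2$, $E$ is invariant under small translations.

To isolate the leading part of $E$, define for $\zeta\in X_N$
\begin{gather*}
w^\zeta_t(s)=\frac{\zeta(s+t)-\zeta(s)}{e^{i(s+t)}-e^{is}}=\sum_k\hat\zeta_kU_k(t)e^{i(k-1)(s+t/2)},\\
H(\zeta)=\Big[\frac1N\sum_n|1+w^\zeta_t(s_n)|^{-\al}\Big]+\frac\al2\Big(1+2\hat\zeta_1+\sum_kk|\hat\zeta_k|^2\Big),
\end{gather*}
where the bracket acts in $t$. Then $L\beta_jH(\zeta_j)$ is the $K_0$-energy of the $j$-th necklace plus $LP_j$ times the area enclosed by $Z_j$. These area terms add up to $L\sum p_j|D_j|$. Therefore
\begin{equation}\label{split}
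E=L\sum_{j=0}^J\beta_jH(\zeta_j)+R,\qquad R=R_1+R_2,\qquad R_2=-\frac12\la\vt,K\vt\ra+L\int_{B_2}\tilde F(x,\psi/L)\,dx .
\end{equation}
Here $R_1$ collects the smooth interactions between vortices: those between different necklaces, and the quadratic part of $K$ within each necklace.

\subsection{Step 4}

\begin{lemma}\label{linear}
We have $DH(0)=0$. For large $N$ the Hessian $\mathcal L=D^2H(0)$ is invertible, and
\[
\|\mathcal L\|_*\lesssim1,\qquad\|\mathcal L^{-1}F\|_*\lesssim\|F\|_*,\qquad\|\mathcal L^{-1}F\|_W\lesssim\|F\|_Y .
\]
If $\|\zeta\|_W\le\frac12$, then
\[
\|DH(\zeta)-\mathcal L\zeta\|_Y\lesssim\|\zeta\|_W^2,\qquad\|D^2H(\zeta)-\mathcal L\|_*\lesssim\|\zeta\|_W .
\]
The constants depend only on $\al$.
\end{lemma}

\begin{proof}
For $|w|<1$,
\[
|1+w|^{-\al}=1-\al\re w+\frac{\al^2}4|w|^2+\frac{\al(\al+2)}4\re w^2+\Pi(w),
\]
where $\Pi$ is an absolutely convergent series in $w,\bar w$ with terms of degree at least three. The average of $w_t^\zeta(s_n)$ over $n$ is $\hat\zeta_1$, so the linear terms of $H$ cancel. Put $b_k=k^2\lambda_k$ and $h_n=[U_{1+n}U_{1-n}]$. The quadratic part of $H$ is $\al/4$ times
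\[
\sum_k(\al b_k+2k)|\hat\zeta_k|^2+(\al+2)\re\sum_nh_n\hat\zeta_{1+n}\hat\zeta_{1-n},\qquad\hat\zeta_0=0 .
\]
The modes $1$ and $2$ decouple, and contribute $2(\al+2)\hat\zeta_1^2$ and $(\al b_2+4)|\hat\zeta_2|^2$. For $n\ge2$ we get a Hermitian form in $(\hat\zeta_{1+n},\overline{\hat\zeta_{1-n}})$, with matrix
\[
\mathsf M_n=\begin{pmatrix}\al b_{1+n}+2(1+n)&(\al+2)h_n\\(\al+2)h_n&\al b_{1-n}+2(1-n)\end{pmatrix}.
\]
For fixed $n$ and $N\to\infty$, Proposition \ref{weights} gives $b_{1\pm n}\to(1\pm n)^2$ and $h_n\to1-n^2$. Hence
\[
\det\mathsf M_n\to4(\al+1)n^2(1-n^2)\ne0 .
\]
For large $n$ we use $U_{1+n}+U_{1-n}=2\cos(nt/2)$. With $b=b_{1+n}\gtrsim n^2/\log(2n)$, it gives $b_{1-n}=b+O(\sqrt b)$ and $h_n=-b+O(\sqrt b)$. So, uniformly in $N$,
\[
\frac{\mathsf M_n}{b}\to\begin{pmatrix}\al&-(\al+2)\\-(\al+2)&\al\end{pmatrix}\qquad\text{as }n\to\infty ,
\]
and this matrix is invertible. For large $N$ and all $n\geq2$ we conclude that $b_{1-n}\asymp b_{1+n}$, $|\mathsf M_n|\lesssim b_{1+n}$ and $|\mathsf M_n^{-1}|\lesssim1/b_{1+n}$. This proves the linear estimates.

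Since $|w_t^\zeta|\le\|\zeta\|_W$ and $[N^{-1}\sum_n|w^\xi_t(s_n)|^2]=\|\xi\|_*^2$, the bound on $D^2H(\zeta)-\mathcal L$ follows from $|D^2\Pi(w)|\lesssim|w|$. Finally,
\[
(DH(\zeta)-\mathcal L\zeta)\xi=2\re\Big[\frac1N\sum_n\pa_w\Pi(w_t^\zeta(s_n))\,w_t^\xi(s_n)\Big].
\]
The discrete Fourier coefficients of $n\mapsto w_t^\zeta(s_n)$ are bounded by the numbers $|k||\hat\zeta_k|$, for every $t$. Products become cyclic convolutions. So the coefficients of $\pa_w\Pi(w_t^\zeta)$ are bounded by a sequence $(\Gamma_l)_{l\in\mathbb Z/N}$ which is independent of $t$ and satisfies $\sum\Gamma_l\lesssim\|\zeta\|_W^2$. The $k$-th coefficient of the functional is then at most $2[\,|U_k|\,]\Gamma_{1-k}\lesssim|k|\lambda_k\Gamma_{1-k}$. Summing over $k$ gives the remaining estimate.
\end{proof}

\subsection{Step 5}

The layer exerts a large force on the vortices and reacts strongly when they move. The next lemma shows that, to leading order, its only effect is the pressure already included in $H$. The proof moves the layer together with the vortices. For $\xi\in X_N^{J+1}$ put $\|\xi\|_\rho=\|\xi'\|_{L^2}+\rho^{-1}\|\xi\|_{L^2}$.

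\begin{lemma}\label{remainder}
For all large $N$ and all $0<\rho\le\rho_0$,
\[
|D_\zeta R\,\xi|\lesssim\rho\ell(\rho)\|\xi\|_\rho .
\]
If in addition $N\ge N(\rho)$, then $|D_\zeta^2R(\xi,\xi)|\lesssim\rho\ell(\rho)\|\xi\|_\rho^2$. The constants do not depend on $\rho$.
\end{lemma}

\begin{proof}
The first two derivatives of $R_1$ are $O(\|\xi\|_{L^2})$ and $O(\|\xi\|_{L^2}^2)$, which is enough. We turn to $R_2$.

\emph{An extension of $\xi$.} Fix $\chi\in C_c^\infty(-1,1)$ with $\chi(0)=1$. In the coordinates \eqref{polar} let
\[
X=\chi\Big(\frac{\tau-1}\rho\Big)r_je^{i\varphi_j}\xi_j(s),
\]
and let $X=0$ elsewhere. This field is supported in the union $T$ of the cells $T_{jn}=\{|\tau-1|\le\rho,\ |s-s_n|\le\pi/N\}$.

Let $M_{jn}$ be $\|\xi\|_\rho$ plus the discrete Hardy--Littlewood maximal function, in $n$, of the sequence $\max_{|s-s_n|\le\pi/N}(|\xi_j'|+|\xi_j|/\rho)$. Put $M=M_{jn}$ on $T_{jn}$. On an interval $I$ one has $\max_I|\phi|^2\le2|I|^{-1}\int_I|\phi|^2+2|I|\int_I|\phi'|^2$. Together with Bernstein's inequality and the maximal theorem, this gives
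\[
\frac1N\sum_{j,n}M_{jn}^2\lesssim\|\xi\|_\rho^2 .
\]
Moreover
\[
\Delta(x,y):=\frac{|X(x)-X(y)|}{|x-y|}\lesssim M(x)\qquad(x\in T,\ y\in B_2).
\]
If $y$ lies in the same collar \eqref{polar} as $x$, this follows by changing first $\tau$ and then $s$. Otherwise $|x-y|\gtrsim1$, and we use $\|X\|_{L^\infty}\lesssim\|\xi\|_\rho$. In particular $|DX|\lesssim M$ on $T$.

We claim that, for $k=1,2$,
\begin{equation}\label{integrals}
\int_TM^kV\,dx+\int_{B_2}\int_{B_2}\frac{\Delta(x,y)^k}{|x-y|^\al}\,\big(d\mu(y)+dy\big)\,dx\lesssim\rho\ell(\rho)\|\xi\|_\rho^k .
\end{equation}
In the $j$-th collar, $|x-z_{jn'}|\asymp|\tau-1|+|s-s_{n'}|$. The other necklaces contribute $O(1)$ to $V$. Summing over $n'$, we get
\[
\int_{T_{jn}}V\lesssim\frac1N\int_0^\rho\int_0^\pi(t+s)^{-\al}\,ds\,dt\lesssim\frac{\rho\ell(\rho)}N .
\]
This bounds the first term in \eqref{integrals}, and the part of the second where $x\in T$. If $x\notin T$, only $y\in T$ contributes. The part with $dy$ is then $\lesssim\int_TM^k$. For $y=z_a$ we have $|x-z_a|\gtrsim\rho$ and $\Delta\lesssim\rho M_a/|x-z_a|$, so the integral in $x$ is $\lesssim\rho\ell(\rho)M_a^k$. This proves \eqref{integrals}.

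\emph{The first derivative.} For small $t$, the map $\Phi_t=\mathrm{id}+tX$ carries the vortices and regions of $\zeta$ to those of $\zeta+t\xi$. Let $\vt_t,\psi_t$ be the corresponding solution of \eqref{layer}. Put
\[
\mathcal J_t=\det D\Phi_t,\qquad\eta_t=(\vt_t\circ\Phi_t)\mathcal J_t,\qquad \mathsf K_t(x,y)=K(\Phi_t(x)-\Phi_t(y)).
\]
Then $\tilde\psi_t:=\psi_t\circ\Phi_t=\mathsf K_t(\mu+\eta_t)$ and $\eta_t=f(x,\tilde\psi_t/L)\mathcal J_t$. Changing variables,
\[
R_2(t)=-\frac12\la\eta_t,\mathsf K_t\eta_t\ra+L\int\tilde F(x,\tilde\psi_t/L)\mathcal J_t\,dx .
\]
The family $\eta_t$ is smooth in $L^\infty$ by the implicit function theorem, since $f=A$ near the vortices. Dots denote derivatives in $t$. The terms containing $\dot\eta$ cancel, and we obtain
\begin{equation}\label{first}
\dot R_2=\la\eta,\dot{\mathsf K}\mu\ra+\frac12\la\eta,\dot{\mathsf K}\eta\ra+L\int\tilde F\dot{\mathcal J}\,dx .
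\end{equation}
At $t=0$ we have $|\pa_t^k\mathsf K|\lesssim\Delta^k|x-y|^{-\al}$ and $|\pa_t^k\mathcal J|\lesssim M^k1_T$ for $k=1,2$. Also $L|\tilde F|\le A|\psi|\lesssim V$. So \eqref{integrals} gives the first estimate.

\emph{The second derivative.} Let $v=\dot{\mathsf K}(\mu+\vt)$ at $t=0$, so that $|v|\lesssim MV$ on $T$. Differentiating \eqref{first},
\[
\ddot R_2(0)=\la\vt,\ddot{\mathsf K}\mu\ra+\frac12\la\vt,\ddot{\mathsf K}\vt\ra+L\int\tilde F\ddot{\mathcal J}\,dx+\la\dot\eta,v\ra+\int\vt\,(v+K\dot\eta)\dv X\,dx .
\]
The first three terms are bounded by \eqref{integrals}. For the others we use
\[
\dot\eta=\vt\dv X+L^{-1}f'\,(v+K\dot\eta),\qquad f'=f_j'(\psi/L)\ \text{ in }D_j .
\]
For $N\ge N(\rho)$, \eqref{thin} shows that $f'$ vanishes outside $T$. Where $f'\ne0$ we have $V\lesssim L$. Hence $\dot\eta=O(M1_T)+L^{-1}f'K\dot\eta$. Since $K$ is bounded on $L^2(B_2)$, we get $\|\dot\eta\|_{L^2}\lesssim\|M\|_{L^2(T)}$. The last two terms are therefore
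\[
\lesssim\int_T\big(M^2V+M|K\dot\eta|\big)\lesssim\int_TM^2V,
\]
and \eqref{integrals} applies once more.
\end{proof}

\begin{prop}\label{reduction}
For large $N$ there is a smooth function $\zeta=\zeta_N(c,\varphi)$ on $\overline{\mathcal G}\times\T^{J+1}$ along which $D_\zeta E=0$ and $D^2_\zeta E$ is invertible. As $N\to\infty$, uniformly in $(c,\varphi)$,
\[
\|\zeta_N\|_W\to0,\qquad E(c,\varphi,\zeta_N)=C_N+\mathcal E(c)+o(1),
\]
where $C_N$ does not depend on $(c,\varphi)$.
\end{prop}

\begin{proof}
We first show that
\begin{equation}\label{small}
\|D_\zeta R\|_Y=o(L),\qquad\|D_\zeta R\|_*=o(L^{1/2}),\qquad\|D_\zeta^2R\|_*=o(L).
\end{equation}
Apply Lemma \ref{remainder} with $\rho=2^{-m}\rho_0$ to functions $\xi$ with frequencies $2^m\le|k|<2^{m+1}$. It shows that the coefficients of $D_\zeta R$ in this range have $\ell^2$ norm $\lesssim\ell(2^{-m}\rho_0)$. By Cauchy--Schwarz and Proposition \ref{weights},
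\[
\frac{\|D_\zeta R\|_Y}L\lesssim\sum_{2^m\le N}(m+1)2^{-m/2}\,\frac{\ell(2^{-m}\rho_0)}L .
\]
The last quotient is bounded, and tends to $0$ for each fixed $m$. So the sum tends to $0$. Next, Proposition \ref{weights} gives $\|\xi\|_\rho\lesssim(L^{1/2}+\rho^{-1})\|\xi\|_*$. Letting first $N\to\infty$ and then $\rho\to0$ in Lemma \ref{remainder}, we get the other two estimates.

By \eqref{split}, the equation $D_\zeta E=0$ reads
\[
\zeta_j=-\mathcal L^{-1}\Big(DH(\zeta_j)-\mathcal L\zeta_j+\frac{D_{\zeta_j}R}{L\beta_j}\Big),\qquad 0\le j\le J.
\]
By Lemma \ref{linear} and \eqref{small}, the right side maps any fixed small $\|\cdot\|_W$-ball into its interior once $N$ is large. On that convex set it is a contraction for $\|\cdot\|_*$. This gives $\zeta_N$, its convergence to $0$, and the invertibility of $D_\zeta^2E$. Smoothness follows from the implicit function theorem.

The contraction estimate also gives $\|\zeta_N\|_*\lesssim L^{-1}\|D_\zeta R|_{\zeta=0}\|_*=o(L^{-1/2})$. Since $\zeta_N$ is critical and $\|D_\zeta^2E\|_*\lesssim L$,
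\[
E(c,\varphi,\zeta_N)-E(c,\varphi,0)=O(L\|\zeta_N\|_*^2)=o(1).
\]

It remains to compute $R$ at $\zeta=0$. Write $L\tilde F(x,\psi/L)=\bar a\psi+LG(x,\psi/L)$. The function $G(x,t)$ is Lipschitz in $t$ and vanishes for $t\le t_0$. By \eqref{thin}, the last term is supported within distance $d_N$ of the circles. Near the $j$-th circle, replace $\psi$ in it by $\gamma\sum_n|x-z_{jn}|^{-\al}$. This changes the integrand by $O(1)$ and the integral by $O(d_N)$. The resulting integral does not depend on $(c,\varphi)$.

Finally, $\|\vt-\bar a\|_{L^2}\to0$, the necklaces converge weakly to $\sigma\nu_j$, and the functions $K\bar a$ are equicontinuous. Up to a term independent of $(c,\varphi)$ and an error $o(1)$, we get
\[
R=\sigma^2\sum_{i<j}\la\nu_i,K\nu_j\ra+\sigma\sum_j\la\nu_j,K\bar a\ra+\frac12\la\bar a,K\bar a\ra .
\]
This equals $\mathcal E(c)$ plus self-interactions, which do not depend on $c$.
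\end{proof}

By Lemma \ref{minimum} and \eqref{thin}, we can now fix $N$ so large that
\begin{equation}\label{fixN}
\min_{\overline{\mathcal G}\times\T^{J+1}}E(c,\varphi,\zeta_N)<\min_{\pa\mathcal G\times\T^{J+1}}E(c,\varphi,\zeta_N),\qquad \|\vt-\bar a\|_{L^1}<\frac\ep8\ \text{ along }\zeta_N .
\end{equation}

\subsection{Step 6}

We first construct one vortex core in a weak external potential $w$. Fix a smooth radial nonincreasing function $\Theta_0$, supported in $\overline{B_1}$ and constant near the origin, with $\int\Theta_0=\gamma$.

\begin{lemma}\label{cores}
For $w$ near $0$ in $C(\overline{B_2})$ there are $\Theta[w]\in C(\overline{B_2})$, $b[w]\in\R^2$ and $\mathcal D[w]\in\R$, depending smoothly on $w$, with the following properties.
\begin{enumerate}
\item $\Theta[w]$ is nonnegative and supported in $B_{3/2}$, and $\Theta[0]=\Theta_0$.
\item $\Theta[w]=h_w(K_0\Theta[w]+w-b[w]\cdot y)$ in $B_2$, for some $h_w\in C^\infty(\R)$. The function $h_w$ vanishes on a half-line, which contains the values of its argument for $|y|\ge3/2$.
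\item $\mathcal D[0]=0$ and $d\mathcal D=-\la w,d\Theta\ra$.
\end{enumerate}
\end{lemma}

\begin{proof}
On the $n$-th angular mode, $K_0$ acts through the kernel
\[
\mathsf k_n(r,r')=\int_0^{2\pi}\frac{\cos ns\,ds}{|r-r'e^{is}|^\al}=\frac{2\pi}{\Gamma(\al/2)}\int_0^\infty t^{\frac\al2-1}e^{-t(r^2+r'^2)}\mathrm I_n(2trr')\,dt .
\]
The modified Bessel functions $\mathrm I_n$ are positive and strictly decreasing in $n$. So $\mathsf k_1>\mathsf k_n>0$ for $n\ge2$ and $r\ne r'$. Let $\Psi=K_0\Theta_0$. Then $\Psi'(r)=\int\mathsf k_1\Theta_0'\,r'dr'<0$ for $r>0$. Hence $\Theta_0=h(\Psi)$, with $h$ smooth, nondecreasing and zero on $(-\infty,\Psi(1)]$. Put $q=h'(\Psi)\ge0$, so that $|\Psi'|=\int\mathsf k_1q|\Psi'|\,r'dr'$.

\emph{The kernel.} We determine the solutions of $v=K_0(qv)$ by the usual Perron--Frobenius argument. A cosine or sine coefficient $v_n(r)$, with $n\ge1$, satisfies $|v_n|\le\int\mathsf k_nq|v_n|\,r'dr'$. Multiply by $q|\Psi'|r$ and integrate. For $n\ge2$ this forces $qv_n=0$, and so $v_n=0$. For $n=1$ it forces $qv_1$ to have one sign. Apply this to $v_1-t\Psi'$, with $t$ chosen so that $\int q(v_1-t\Psi')\,dr=0$. We get $v_1=t\Psi'$.

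The radial solutions form a finite dimensional space, by compactness. Let $e_1,\dots,e_m$ be a basis, possibly empty. No nonzero solution vanishes identically on $\{q>0\}$, and $\Psi$ is strictly monotone. So there are $h_1,\dots,h_m\in C_c^\infty(\{h'>0\})$ for which the matrix $(\la h_i(\Psi),e_l\ra)_{i,l}$ is invertible.

\emph{The nonlinear problem.} For $\Lambda\in\R^m$ let $h_\Lambda=h+\sum\Lambda_ih_i$. This function is nonnegative for small $\Lambda$. Let $\mathsf H_i$ and $\mathsf H_\Lambda$ be the primitives of $h_i$ and $h_\Lambda$ that vanish near $-\infty$. With $\Theta=h_\Lambda(v)$, we solve for $(v,\Lambda,b)\in C(\overline{B_2})\times\R^m\times\R^2$ the system
\begin{equation}\label{coresystem}
v=K_0\Theta+w-b\cdot y,\qquad\int y\,\Theta=0,\qquad\int \mathsf H_i(v)=\int \mathsf H_i(\Psi).
\end{equation}
For $w=0$ it has the solution $(\Psi,0,0)$. The linearization there is Fredholm of index zero. An element of its kernel satisfies
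\[
\dot v=K_0\dot\Theta-\dot b\cdot y,\qquad\dot\Theta=q\dot v+\sum\dot\Lambda_ih_i(\Psi),\qquad\int y\,\dot\Theta=0,\qquad\la h_i(\Psi),\dot v\ra=0 .
\]
Testing the first equation with $q\nabla\Psi=\nabla\Theta_0$ gives $\gamma\dot b=0$. Testing it with $qe_l$ gives $\dot\Lambda=0$. So $\dot v$ is a combination of $\pa_1\Psi$, $\pa_2\Psi$ and the $e_l$, and the last two conditions give $\dot v=0$. The implicit function theorem now yields properties 1 and 2.

For property 3, let
\[
\mathcal D=\frac12\la\Theta,K_0\Theta\ra-\la\Theta,v\ra+\int \mathsf H_\Lambda(v)-\sum_i\Lambda_i\int \mathsf H_i(\Psi)+\text{const}.
\]
By \eqref{coresystem}, $d\mathcal D=\la K_0\Theta-v,d\Theta\ra=\la b\cdot y-w,d\Theta\ra=-\la w,d\Theta\ra$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{core}]
Let $z$ be close to the compact set of configurations $(c,\varphi,\zeta_N(c,\varphi))$. Let $\delta>0$ be small and $\tau=\delta^\al$. We look for $\theta=\vt+\sum_a\theta_a$, where
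\[
\theta_a(x)=\delta^{-2}\Theta_a\Big(\frac{x-z_a}\delta\Big),\qquad\Theta_a=\Theta[\tau w_a],\qquad\psi=K\theta .
\]
The unknowns $\vt\in L^\infty(B_2)$ and $w_a\in C(\overline{B_2})$ are required to satisfy
\begin{equation}\label{coupled}
\vt=f(x,\psi/L),\qquad w_a(y)=(\psi-K_0\theta_a)(z_a+\delta y).
\end{equation}

\emph{Solving \eqref{coupled}.} Work locally in $z$, with the regions $D_j$ fixed. Prescribe $\vt=A$ on small fixed disks around the vortices, and impose the first equation only outside these disks. Regard $\tau$ and $\delta$ as independent parameters. The system is then smooth in all its variables near $\tau=\delta=0$, because the singular self-interaction of each core has been removed.

At $\tau=\delta=0$, the first equation is the contraction \eqref{layer}, and the second gives $w_a$ explicitly. The implicit function theorem provides a locally unique solution, smooth in $(\tau,\delta,z)$. The lower bound in \eqref{V} uses only upper bounds for the distances to the vortices, and the $\theta_a$ are nonnegative with mass $\gamma+o(1)$. So $\psi>2t_0L$ near the curves. Thus \eqref{coupled} holds everywhere, and the local solutions agree on overlaps and commute with small translations.

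\emph{The reduced energy.} Define
\begin{align*}
E_\delta(z)={}&\frac12\sum_{a\ne b}\la\theta_a,K\theta_b\ra+\frac12\sum_a\la\theta_a,(K-K_0)\theta_a\ra\\
&-\frac12\la\vt,K\vt\ra+L\int_{B_2}F(x,\psi/L)\,dx+\frac1\tau\sum_a\mathcal D[\tau w_a].
\end{align*}
Since $\mathcal D[w]=O(\|w\|^2)$, this is smooth in $(\tau,\delta,z)$, and it equals $E(z)$ at $\tau=\delta=0$. Hence $E_\delta\to E$ in $C^2$.

Along $\zeta_N$ the Hessian $D_\zeta^2E$ is invertible. So $D_\zeta E_\delta=0$ has a smooth solution $\zeta_{N,\delta}(c,\varphi)$, which tends uniformly to $\zeta_N$. By \eqref{fixN}, for small $\delta$ the function $E_\delta(c,\varphi,\zeta_{N,\delta})$ attains its minimum in $\mathcal G\times\T^{J+1}$. There, the derivatives of $E_\delta$ in $c$, $\varphi$ and $\zeta$ vanish. The derivative in $c_0$ vanishes too, by translation invariance. We have found a critical point $z$ of $E_\delta$.

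\emph{Critical points give solutions.} Each $w_a$ is smooth, and $K_0$ gains $2-\al$ derivatives. Property 2 of Lemma \ref{cores} then shows, by iteration, that $\Theta_a$ is smooth.

Now differentiate $E_\delta$ in $z_a$. The terms coming from the variation of $\vt$ cancel, by the first equation in \eqref{coupled}. The variation of each $\Theta_b$ in the first four terms gives $\la w_b,d\Theta_b\ra$. This cancels with the variation of the last term, by property 3. Since $\int\theta_a\nabla K\theta_a=0$, what remains is
\[
\pa_{z_a}E_\delta=\int\theta_a\nabla\psi\,dx .
\]
The argument of $h_{\tau w_a}$ in property 2 is $v_a=\tau\psi(z_a+\delta y)-b_a\cdot y$, where $b_a=b[\tau w_a]$. The field $\Theta_a\nabla v_a$ is the gradient of a compactly supported function. Therefore
\[
b_a\int\Theta_a=\tau\delta\int\theta_a\nabla\psi\,dx .
\]
At the critical point we get $b_a=0$. Hence $\theta=A+\delta^{-2}h_{\tau w_a}(\tau\psi)$ in $B(z_a,2\delta)$.

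Away from the supports of the cores, $\theta$ equals $A$ near the curves, equals $f_j(\psi/L)$ in $D_j$, and vanishes near and outside $\pa B_2$. So near every point, $\theta$ is a smooth function of $\psi=K\theta$. As $\theta$ is bounded, the same iteration gives $\theta\in C_c^\infty(B_2)$, and \eqref{steady} holds. If $\theta_0\ge0$, then $\theta\ge0$.

Finally, the cores have total mass $(J+1)\sigma+o(1)=\ep/4+o(1)$ as $\delta\to0$. By \eqref{close} and \eqref{fixN}, $\theta$ is within $\ep$ of a rotation of $\theta_0$ in $L^1$. Equation \eqref{steady} is invariant under rotations, so we rotate $\theta$ back.
\end{proof}

\section{Rigidity for $p>2/(3-\al)$}\label{secrigid}

\begin{proof}[Proof of Theorem \ref{rigid}]
For $1\le r\le2$ consider the torque across the circle of radius $r$,
\[
\mathcal T_r(f,g)=\int_{|x|<r}\int_{|y|>r}\frac{x^\perp\cdot y}{|x-y|^{2+\al}}\,f(x)g(y)\,dy\,dx .
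\]
Let $q=\min(p,2)$, so that $(3-\al)q>2$, and put
\[
\mathcal N_r(f)=\|f\|_{L^p}+\sup_{0<\rho\le1}\Big(\frac1\rho\int_{||x|-r|<\rho}|f|^q\Big)^{1/q}.
\]
We claim that, with absolute convergence whenever the right side is finite,
\begin{equation}\label{torque}
|\mathcal T_r(f,g)|\lesssim\mathcal N_r(f)\mathcal N_r(g).
\end{equation}
The kernel is at most $2|x-y|^{-1-\al}$. The region $|x-y|>1$ is handled by H\"older's inequality, because $(1-\al)p<2$. If $\rho/2<|x-y|\le\rho\le1$, both points lie within $\rho$ of the circle. By Young's inequality this region contributes
\[
\lesssim\rho^{-1-\al}\rho^{4-4/q}\rho^{2/q}\,\mathcal N_r(f)\mathcal N_r(g)=\rho^{3-\al-2/q}\,\mathcal N_r(f)\mathcal N_r(g).
\]
The exponent is positive, so summing over dyadic $\rho$ proves \eqref{torque}.

Let $\theta\in\mathcal V_\Omega$. Testing \eqref{rot} with $(r^2-|x|^2)_+$ gives $\int_{B_r}\theta\,x^\perp\cdot\nabla K_0\theta=0$, whatever the value of $\Omega$. Replace $K_0$ by $(|x|^2+\delta^2)^{-\al/2}$ in this integral. The contribution of $B_r\times B_r$ vanishes by antisymmetry. Letting $\delta\to0$, we obtain $\mathcal T_r(\theta,\theta)=0$.

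Now suppose that $\theta_n\in\bigcup_\Omega\mathcal V_\Omega$ converges to $\theta$ in $L^p$. We apply the weak $(1,1)$ maximal inequality in the variable $r$. It shows that $\mathcal N_r(\theta)<\infty$ for almost every $r$, and that $\mathcal N_r(\theta_n-\theta)\to0$ for almost every $r$ along a subsequence. By \eqref{torque}, $\mathcal T_r(\theta,\theta)=0$ for almost every $r\in[1,2]$.

Suppose that the closure of $\bigcup_\Omega\mathcal V_\Omega$ had an interior point $\theta$. Given $g\in C_c^\infty$, apply this identity to $\theta$ and to $\theta\pm tg$ with $t$ small. We get $\mathcal T_r(g,g)=0$ for almost every $r$. This fails when $g$ is the sum of two narrow nonnegative bumps at $(\frac12,0)$ and $(0,3)$.
\end{proof}

\end{document}
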